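\documentclass[11pt,reqno]{amsart}
\usepackage{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Fix}{Fix}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}

\newtheorem{thm}{Theorem}[section]
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{cons}[thm]{Construction}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{setup}[thm]{Set-up}

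\title{K-stability is not a property of the K\"ahler class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $n\geq3$ we construct a smooth projective variety $X$
without holomorphic vector fields and an ample class $\alpha$ for which the
K-stability of $(X,L)$ depends on the choice of the line bundle $L$ with
$c_1(L)=\alpha$. It holds exactly when a point of an elliptic curve determined
by $L$ has infinite order. Hence K-stability is not equivalent to any
condition on the K\"ahler metrics in $c_1(L)$. The cause is a smooth divisor
with vanishing $\beta$-invariant whose Rees algebra is not finitely generated.
In particular, the finite generation theorems of the Fano theory fail for
general polarizations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{Background}

Let $X$ be a smooth complex projective variety and $L$ an ample line bundle.
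The Yau--Tian--Donaldson conjecture \cite{Yau93,Tia97,Don02} predicted that
$c_1(L)$ contains a constant scalar curvature K\"ahler (cscK) metric if and
only if $(X,L)$ is K-polystable. Liu \cite{Liu26} recently gave a
five-dimensional counterexample.

One could still hope that K-polystability is equivalent to some weaker
analytic property. For example, Liu's class contains almost cscK metrics
whose limits are complete cscK metrics with cusps \cite{TZ26}. Any analytic
characterization of this kind presupposes a positive answer to the following
question.

\begin{ques}\label{ques:numerical}
Does the K-stability, or the K-polystability, of $(X,L)$ depend only on $X$
and $c_1(L)$?
\end{ques}

We show that the answer is no.

\subsection{Earlier work}
\mbox{}\par\smallskip

\noindent\textbf{The Fano case.}
For $L=-K_X$ the conjecture is a theorem \cite{CDS15,Tia15}. In this case
stability is governed by the invariants $\beta(Z)$ of prime divisors $Z$ over
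$X$ \cite{Fuj19,Li17}, and the algebraic theory rests on finite generation.
Blum and Xu \cite{BX19} proved that a divisor with $\beta(Z)=0$ over a
K-semistable Fano variety has a finitely generated Rees algebra, so that it
comes from a test configuration. Liu, Xu and Zhuang \cite{LXZ22} extended
this to valuations of higher rank and deduced that K-stability and uniform
K-stability agree for Fano varieties.

\medskip
\noindent\textbf{General polarizations.}
A cscK metric forces K-polystability \cite{Sto09,BDL20}. Its existence is
equivalent to several uniform or completed stability conditions
\cite{BJ25,DZ25,Tru26}, which therefore depend only on $c_1(L)$.
K-semistability also depends only on $c_1(L)$; we recall the reason in
Section~\ref{sec:main}. Dervan and Legendre \cite{DL23} defined $\beta$ for
every polarization and related it to the Donaldson--Futaki invariant for
\emph{dreamy} divisors, those whose Rees algebra is finitely generated.

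\medskip
\noindent\textbf{Counterexamples.}
Liu's fivefold builds on the examples of \cite{ACGT08}. It carries a
$\mathbb C^*$-action, and its destabilizing degeneration escapes detection
because a parameter in the polarization is irrational. Liu asks what happens
when the automorphism group is finite. Tian and Zhang \cite{TZ26} raise the
same problem and report a candidate which they have not verified. Hattori
\cite{Hat26} had earlier separated K-stability from uniform K-stability for
certain pairs and surfaces which are not klt.

\subsection{The main theorem}

Throughout, stability is tested on all normal ample test configurations of
all exponents, as in \cite{Liu26}.

\begin{alphthm}\label{thm:A}
Let $n\geq3$. There exist a smooth projective variety $X$ of dimension $n$,
an ample line bundle $L_0$ on $X$, an elliptic curve $E$, and a surjective
homomorphism $\tau\colon\Pic^0(X)\to\Pic^0(E)$ with the following
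properties. Let $P\in\Pic^0(X)$ and $L=L_0\otimes P$.
\begin{enumerate}
\item $H^0(X,T_X)=0$, and $(X,L)$ is K-semistable.
\item If $\tau(P)$ has infinite order, then $(X,L)$ is K-stable.
\item If $\tau(P)$ has finite order, then $(X,L)$ is not K-polystable.
\item The class $c_1(L)=c_1(L_0)$ contains no extremal K\"ahler metric.
\end{enumerate}
\end{alphthm}

The threefold is easy to describe. Let $M$ be a line bundle of degree two on
$E$. Let $C$ be a hyperelliptic curve of genus $19$, with hyperelliptic line
bundle $H$. A tensor of rank two in $H^1(E,M^{-1})\otimes H^0(C,H)$ defines
an extension
\[
0\to M^{-1}\boxtimes H\to\cE\to\cO_{E\times C}\to0.
\]
Then $X=\mathbb P(\cE)$, and $L_0$ is $\cO_X(1)$ twisted by $M\boxtimes H$.

Parts (1), (2) and (4) show that the Yau--Tian--Donaldson conjecture fails in
the absence of vector fields. Parts (2) and (3) show more: no change on its
metric side can repair it.

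\begin{cor}\label{cor:numerical}
In every dimension $n\geq3$ the following hold.
\begin{enumerate}
\item Neither K-stability nor K-polystability of $(X,L)$ is equivalent to
any property of the pair $(X,c_1(L))$.
\item There is a smooth polarized family over an elliptic curve whose
K-stable fibers are exactly those over the points of infinite order. Thus the
K-stable locus and its complement can both be dense in the Euclidean topology.
\end{enumerate}
\end{cor}

The first statement rules out every characterization in terms of singular or
approximate metrics, energy functionals, geodesic rays, or flows in the class
$c_1(L)$.

\subsection{Failure of finite generation}

Put $S=-nK_X\cdot L^{n-1}/L^n$. For a prime divisor $Z\subset X$, the
invariant of \cite{DL23} is
\begin{equation}\label{eq:beta}
\beta_L(Z)=L^n+\int_0^{T}\Bigl(S\vol(L-xZ)
+\frac{d}{dt}\Big|_{t=0}\vol(L-xZ+tK_X)\Bigr)dx,
\end{equation}
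where $T$ is the pseudoeffective threshold of $Z$.

\begin{alphthm}\label{thm:B}
The variety $X$ of Theorem~\ref{thm:A} contains a smooth prime divisor $Z$
such that $\beta_L(Z)=0$ for every $L=L_0\otimes P$. The algebra
$\bigoplus_{m,j\geq0}H^0(X,mL-jZ)$ is finitely generated if and only if
$\tau(P)$ has finite order.
\end{alphthm}

So the theorems of \cite{BX19,LXZ22} do not extend to arbitrary
polarizations, even for a smooth divisor on a K-stable manifold. Unlike in
the Fano case, K-stability does not imply $\beta>0$ for all divisors. This
obstruction involves no irrational number and is independent of the one in
\cite{ACGT08,Liu26}.

\begin{rem}
The uniform correspondences of \cite{BJ25,DZ25,Tru26} are not affected.
Neither are the cohomological versions of K-stability in \cite{DR17,SD18},
which are numerical by definition and are not satisfied by our example.
We leave Question~\ref{ques:numerical} open for surfaces.
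\end{rem}

\subsection{Sketch of the proofs}

The variety $X$ is a nonsplit $\mathbb P^1$-bundle over a product of curves,
and $Z$ is a section. We choose the numerical data so that the
Donaldson--Futaki invariant of the deformation to the normal cone of $Z$
vanishes at the Seshadri constant, which is $1$. Ross and Thomas
\cite{RT07} observed that such an endpoint gives a test configuration only
under a global generation hypothesis. Here $L-Z$ is semiample exactly when
$\tau(P)$ is torsion, as in Zariski's example of a section ring which is not
finitely generated \cite{Zar62}.

The main task is to exclude all other test configurations. We begin as in
\cite[Section~4]{Liu26}: we split the sections into blocks according to their
order along $Z$, apply Chow stability to each block, and average the concave
transform over slices. From there our argument is different. We show that a
vanishing invariant makes the transform a sum of contributions from the
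individual curves. A nonzero contribution produces a fiber in a base locus,
and removing a multiple of this fiber improves the Chow inequality, in the
spirit of the blow-up arguments of \cite{Sto09,Sze15}. Hence the transform is
an affine function of the order along $Z$. A positive slope contradicts the
infinite order of $\tau(P)$, and a negative slope contradicts the
nonsplitting of the bundle. No result of \cite{Liu26} is assumed.

\subsection{Structure of the paper}

Section~\ref{sec:prelim} states the results that we quote.
Section~\ref{sec:variety} constructs $X$ and studies $Z$.
Section~\ref{sec:affine} proves that the concave transform of a test
configuration with zero invariant is affine, and Section~\ref{sec:class}
proves that such a test configuration is trivial. Section~\ref{sec:main}
deduces the statements above.

\section{Preliminaries}\label{sec:prelim}

We work over $\mathbb C$ and use additive and multiplicative notation for
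line bundles interchangeably.

\subsection{Test configurations and filtrations}

\begin{defn}
A polarized manifold $(X,L)$ is \emph{K-semistable} if
$\DF(\cX,\cL)\geq0$ for every normal ample test configuration
$(\cX,\cL)$ with generic fiber $(X,L^r)$, for every $r\geq1$. It is
\emph{K-stable} if moreover equality holds only for trivial test
configurations, and \emph{K-polystable} if equality holds only for products.
Twisting the action on $\cL$ by a character is allowed in both cases.
\end{defn}

Put $R_m=H^0(X,mL)$ and $R=\bigoplus_{r\mid m}R_m$. By a \emph{filtration}
of $R$ we mean a decreasing, multiplicative, linearly bounded
$\mathbb Z$-filtration. We describe it by its weight function
\[
w(s)=\max\{\lambda\mid s\in\mathcal F^\lambda R_m\},\qquad w(0)=+\infty.
\]
Thus $w(ss')\geq w(s)+w(s')$, and $|w|=O(m)$ on $R_m\setminus\{0\}$. A
subspace inherits the restricted weight. An element of a quotient receives
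the largest weight of its lifts. The \emph{total weight} and the \emph{mean
weight} of a filtered vector space are the sum and the average of its jumps,
counted with multiplicity.

\begin{thm}[{\cite[Sections 2--3 and Corollary B]{BHJ17}}]\label{thm:tc}
An ample test configuration of exponent $r$ induces a filtration of $R$ with
finitely generated Rees algebra. Conversely, after enlarging $r$, every such
filtration comes from an ample test configuration, which is normal if the
associated graded ring is reduced. For large $m$ divisible by $r$, the
dimension and the total weight of $R_m$ have expansions
\[
a_0m^n+a_1m^{n-1}+O(m^{n-2}),\qquad b_0m^{n+1}+b_1m^n+O(m^{n-1}).
\]
We have $S=2a_1/a_0$ and
\begin{equation}\label{eq:DF}
a_0\DF=Sb_0-2b_1.
\end{equation}
A normal ample test configuration is trivial if and only if the limit
distribution of the normalized jumps $w/m$ is concentrated at one point.
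\end{thm}

If the Rees algebra is finitely generated, then the supremum of $w(s)/m$ over
all $m>0$ and $0\neq s\in R_m$ is attained, namely by one of the generators.

\subsection{Concave transforms}

Let $\nu$ be the $\mathbb Z^n$-valued valuation of a flag of smooth
subvarieties, and let $\Omega$ be the Okounkov body of $L$. For
$\lambda\in\mathbb R$, let $\Omega^\lambda$ be the closure of
\[
\{\nu(s)/m\mid m>0,\ 0\ne s\in R_m,\ w(s)\geq\lambda m\}.
\]
By taking products of sections, we see that this set is closed under rational
convex combinations. The \emph{concave transform} of the filtration is
$G(u)=\sup\{\lambda\mid u\in\Omega^\lambda\}$. By definition,
\begin{equation}\label{eq:wG}
w(s)\leq mG(\nu(s)/m),\qquad \sup_\Omega G=\sup_{m,s}w(s)/m.
\end{equation}

\begin{thm}[{\cite[Theorem 1.11]{BC11}, \cite{WN12}}]\label{thm:BC}
The function $G$ is bounded, concave and upper semicontinuous. If
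$\lambda_{m,l}$ are the jumps of $R_m$, then
$m^{-n}\sum_l\delta_{\lambda_{m,l}/m}$ converges weakly to the image under
$G$ of Lebesgue measure on $\Omega$.
\end{thm}

Our Okounkov bodies will be polytopes, so $G$ will be continuous on all of
$\Omega$ \cite[Theorem~10.2]{Roc70}. For $\alpha\in\nu(R_m\setminus\{0\})$,
put
\[
w_m(\alpha)=\max\{w(s)\mid s\in R_m,\ \nu(s)=\alpha\}.
\]
The dimension of a subspace equals the number of values that $\nu$ takes on
it. Hence the numbers $w_m(\alpha)$ are the jumps of $R_m$. For the same
reason, the jumps of a subquotient $\{\nu\geq\alpha'\}/\{\nu\geq\alpha''\}$
are the $w_m(\alpha)$ with $\alpha'\leq\alpha<\alpha''$ in the lexicographic
order.

\subsection{Products of curves}

We use two classical results. A curve of genus $g\geq1$ embedded by a
complete linear system of degree at least $2g+1$ is Chow stable
\cite[Theorem~4.15]{Mum77}. A smooth projective subvariety is Chow polystable
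if and only if it can be moved to a balanced position \cite{Zha96,Luo98}.
They are combined in the same way in \cite[Section~4]{Liu26}.

\begin{lem}\label{lem:chow}
Let $Y=\prod C_i$ be a product of curves of genera $g_i\geq1$, and let
$N=\boxtimes N_i$ with $\deg N_i\geq2g_i+1$. For a filtration of
$\bigoplus_lH^0(Y,lN)$, let $\overline w_l$ be the mean weight in degree $l$.
Then $\overline w_1\leq\liminf_{l\to\infty}\overline w_l/l$.
\end{lem}

\begin{proof}
Each $N_i$ has a balanced metric. The product metric on $N$ is balanced,
because its Bergman function is the product of those of the factors. So the
embedding by $|N|$ is Chow semistable. By Mumford's numerical criterion
\cite[Theorem~2.9]{Mum77}, the inequality holds for the filtration generated
by the weights in degree one. By multiplicativity, the given filtration has
weights at least as large as the generated one.
\end{proof}

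\section{The variety and the divisor}\label{sec:variety}

Fix $n\geq3$ and put $k=n-2$.

\subsection{The numerical data}

For integers $d,g\geq2$ and $0\leq x\leq1$, define
\begin{gather*}
h_0(x)=(k+1)(1-x),\qquad h_i(x)=d(i+x)\quad(1\leq i\leq k),\\
p=\prod_{i=0}^kh_i,\qquad q=(1-g)\,p\sum_{i=1}^k\frac1{h_i},\qquad
S=\frac{p(0)+2\int_0^1q}{\int_0^1p}.
\end{gather*}
No two of the $h_i$ are proportional, and $p(1)=q(1)=0$. Let $F$ be the
polynomial with
\[
F''=2q-Sp,\qquad F(0)=0,\qquad F'(0)=p(0).
\]
It is the extremal polynomial of \cite{ACGT08} for a class which degenerates
at $x=1$.

\begin{lem}\label{lem:F}
We can choose $d,g\geq2$ so that $F(1)=F'(1)=0$ and $F>0$ on $(0,1)$.
\end{lem}

\begin{proof}
The definition of $S$ gives $F'(1)=0$. Put $\gamma=(g-1)/d$,
$\rho(x)=\sum_{i=1}^k(i+x)^{-1}$ and $\overline x=\int xp/\int p$, so that
$q=-\gamma\rho p$. Since $\int F''=-p(0)$, we have
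\[
F(1)=-\int_0^1xF''\,dx
=\overline x\,p(0)+2\gamma\int_0^1(x-\overline x)\rho p\,dx.
\]
The last integral is rational. It is negative because $\rho$ is strictly
decreasing. As $p/d^k$ does not depend on $d$, the equation $F(1)=0$
determines a positive rational number $\gamma$ which does not depend on $d$.
Choose $d\geq2$ with $\gamma d\in\mathbb Z$, and put $g=\gamma d+1$.

The function $F''/p=-2\gamma\rho-S$ is strictly increasing on $(0,1)$. It
changes sign, since otherwise $F'(1)=0$ would make $F$ strictly monotone. So
$F$ is concave on some $[0,x_0]$ and strictly convex on $[x_0,1]$. From
$F(1)=F'(1)=0$ we get $F>0$ on $[x_0,1)$. Concavity then gives $F>0$ on
$(0,x_0]$.
\end{proof}

We fix such $d$ and $g$. For $n=3$ we may take $d=2$ and $g=19$, and then
\[
p=4(1-x^2),\qquad q=-36(1-x),\qquad S=-12,\qquad F=4x(1-x)^3.
\]

\subsection{The polarized variety}

\begin{cons}\label{cons:X}
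Let $C_0=E$ be an elliptic curve with a line bundle $M$ of degree $k+1$. Let
$C_1=\dots=C_k=C$ be a curve of genus $g$ with a morphism of degree $d$ to
$\mathbb P^1$, and let $H$ be the pullback of $\cO(1)$. Write $g_i$ for the
genus of $C_i$. Put
\begin{gather*}
B=C_1\times\dots\times C_k,\qquad Y=E\times B,\\
\xi=M^{-1}\boxtimes H\boxtimes\dots\boxtimes H,\qquad
Q=M\boxtimes H\boxtimes H^2\boxtimes\dots\boxtimes H^k.
\end{gather*}
The bundle $H^{\boxtimes k}$ is globally generated and $\dim B=k$, so it has
sections $t_0,\dots,t_k$ with no common zero. Let $e_0,\dots,e_k$ be a basis
of $H^1(E,M^{-1})$. The class $\sum e_i\otimes t_i\in H^1(Y,\xi)$ defines an
extension
\begin{equation}\label{eq:ext}
0\to\xi\to\cE\to\cO_Y\to0.
\end{equation}
Let $\pi\colon X=\mathbb P(\cE)\to Y$ be the bundle of rank one quotients,
and let $Z\simeq Y$ be the section given by $\cE\to\cO_Y$. Then
$\cO_X(Z)=\cO_X(1)\otimes\pi^*\xi^{-1}$, and the normal bundle of $Z$ is
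$\xi^{-1}$. Put
\[
L_0=\cO_X(1)\otimes\pi^*Q.
\]
We identify $\Pic^0(X)=\Pic^0(Y)=\Pic^0(E)\times\Pic^0(B)$ and let $\tau$ be
the first projection. We fix $P\in\Pic^0(X)$ and write $L=L_0\otimes P$.
\end{cons}

For every $b\in B$, the restriction $\cE_b$ of \eqref{eq:ext} to
$E\times\{b\}$ is nonsplit. A line subbundle of $\cE_b$ of nonnegative degree
would map isomorphically to $\cO_E$ and split it. Since $\cE_b$ has slope
$-(k+1)/2\leq-1$, its maximal slope satisfies
\begin{equation}\label{eq:slope}
\mu_{\max}(\cE_b)\leq-1.
\end{equation}
In characteristic zero, $\mu_{\max}$ is multiplied by $l$ under $\Sym^l$, and
by the degree under a finite pullback. We also note that
\begin{equation}\label{eq:LZ}
L-Z=\pi^*\bigl(\tau(P)\boxtimes A\bigr)
\quad\text{for an ample line bundle $A$ on $B$.}
\end{equation}

\begin{prop}\label{prop:geometry}
The line bundle $L$ is ample, and $H^0(X,T_X)=0$.
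\end{prop}

\begin{proof}
\textbf{Step 1.} We check the Nakai--Moishezon criterion. Let $V\subset X$ be
a subvariety of dimension $v>0$. Since $L|_Z=Q\otimes P$ is ample, we may
assume that $V\not\subset Z$. Then
\[
L^v\cdot V=\sum_{l=0}^{v-1}L^{v-1-l}\cdot(L-Z)^l\cdot Z\cdot V+(L-Z)^v\cdot V.
\]
All terms are nonnegative, as $L-Z$ is nef. The term with $l=0$ is positive
if $V$ meets $Z$.

Suppose that $V\cap Z=\emptyset$. On a curve in $\mathbb P(\cE_b)$ disjoint
from $Z$, the map $\pi^*\xi\to\cO_X(1)$ would be an isomorphism. So $\cE_b$
would acquire a trivial summand on a finite cover of $E$, against
\eqref{eq:slope}. Hence $V\to B$ is finite, and $(L-Z)^v\cdot V>0$ by
\eqref{eq:LZ}.

\medskip\noindent
\textbf{Step 2.} We exclude vector fields. Since $H^0(Y,\xi^{-1})=0$, the
group $\Aut^0(X)$ preserves $Z$. It acts on $Y$ by translations of $E$, and
these must preserve the normal bundle of $Z$. Only finitely many translations
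preserve $M$, so the action on $Y$ is trivial. A vector field on $X$ is
therefore given by a traceless endomorphism of $\cE$ preserving $\xi$. It
acts on $\xi$ and $\cO_Y$ by constants $c$ and $-c$. If $c\neq0$, then
\eqref{eq:ext} splits. So $c=0$, and the endomorphism comes from
$H^0(Y,\xi)=0$.
\end{proof}

\subsection{The blocks}

For $0\leq j\leq m$, put
\[
N_{m,j}=(mL-jZ)|_Z=(Q\otimes P)^m\otimes\xi^j,\qquad
V_{m,j}=H^0(Y,N_{m,j}).
\]
The degree of $N_{m,j}$ on $C_i$ is $mh_i(j/m)$. If $m\geq2g+1$ and $j<m$,
then $N_{m,j}$ has no higher cohomology, and $V_{m,j}$ has dimension
\begin{equation}\label{eq:dim}
n_{m,j}=\prod_{i=0}^k\bigl(mh_i(j/m)+1-g_i\bigr)
=m^{n-1}p(j/m)+m^{n-2}q(j/m)+O(m^{n-3}).
\end{equation}

\begin{lem}\label{lem:blocks}
Let $m\geq2g+1$, and consider the restriction maps
$H^0(X,mL-jZ)\to V_{m,j}$ for $0\leq j<m$.
\begin{enumerate}
\item The sum of the dimensions of their cokernels is $O(m^{n-2})$, and so is
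$h^0(X,m(L-Z))$.
\item If $\tau(P)$ has infinite order, then they are all surjective, and no
positive multiple of $L-Z$ has a nonzero section.
\end{enumerate}
\end{lem}

\begin{proof}
The map $H^1(X,mL-(j+1)Z)\to H^1(X,mL-jZ)$ is surjective, and its kernel is
the $j$-th cokernel. So the sum in (1) is at most $h^1(X,m(L-Z))$. By
\eqref{eq:LZ}, the cohomology of $m(L-Z)$ is
$H^*(E,\tau(P)^m)\otimes H^*(B,A^m)$. It has dimension $O(m^k)$, and it is
zero whenever $\tau(P)^m$ is nontrivial.
\end{proof}

\begin{lem}\label{lem:sum}
Let $\phi$ be continuous and concave on $[0,1]$. Then
\[
\sum_{j=0}^{m-1}m\,n_{m,j}\,\phi(j/m)=b_0(\phi)m^{n+1}+b_1(\phi)m^n+o(m^n),
\]
where $b_0(\phi)=\int_0^1p\phi$ and
\begin{equation}\label{eq:profile}
Sb_0(\phi)-2b_1(\phi)=\int_{(0,1)}F\,d(-\phi').
\end{equation}
This number is nonnegative, and it is zero exactly when $\phi$ is affine.
\end{lem}

\begin{proof}
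For an absolutely continuous function $f$,
\[
\sum_{j=0}^mf(j/m)-m\int_0^1f-\frac{f(0)+f(1)}2
=\int_0^1\bigl(mx-\lfloor mx\rfloor-\tfrac12\bigr)f'(x)\,dx.
\]
The right side tends to zero by the Riemann--Lebesgue lemma. We apply this to
$p\phi$ and $q\phi$ and use \eqref{eq:dim}. This gives the expansion, with
$b_1(\phi)=\frac12p(0)\phi(0)+\int q\phi$. Therefore
\[
Sb_0(\phi)-2b_1(\phi)=-p(0)\phi(0)-\int_0^1F''\phi=\int_0^1F'\phi'.
\]
As $\phi'$ is monotone and integrable, $F\phi'$ tends to zero at both ends.
A second integration by parts gives \eqref{eq:profile}. The last assertion
follows from Lemma~\ref{lem:F}.
\end{proof}

Taking $\phi=1$ and using Lemma~\ref{lem:blocks}, we find $a_0=\int p$ and
$2a_1=Sa_0$. So the constant $S$ of this section agrees with the one in
Theorem~\ref{thm:tc}.

\subsection{The divisor \texorpdfstring{$Z$}{Z}}

\begin{prop}\label{prop:Z}
We have $\beta_L(Z)=0$. The algebra $\bigoplus_{m,j\geq0}H^0(X,mL-jZ)$ is
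finitely generated if and only if $\tau(P)$ has finite order. In that case
$(X,L)$ has a normal ample test configuration with $\DF=0$ which is not a
product.
\end{prop}

\begin{proof}
The class $L-xZ$ is ample for $0\leq x<1$ and is not big for $x=1$. For
rational $x\in[0,1)$ and divisible $m$, we have
$\chi(m(L-xZ))=\sum_{j=xm}^m\chi(N_{m,j})$. Comparing the two leading
coefficients gives
\[
(L-xZ)^n=n!\int_x^1p,\qquad
nK_X\cdot(L-xZ)^{n-1}=-n!\Bigl(p(x)+2\int_x^1q\Bigr).
\]
So the integrand of \eqref{eq:beta} is $n!\,(F'(x)-p(x))$, and
$\beta_L(Z)=n!\,F(1)=0$.

Suppose that $\tau(P)$ has infinite order. By Lemma~\ref{lem:blocks}(2), the
supremum of $\ord_Z(s)/m$ over nonzero $s\in R_m$ equals $1$ and is not
attained. So the algebra is not finitely generated.

Suppose that $\tau(P)$ has finite order. Then $L$ and $L-Z$ are semiample.
The algebra is $\bigoplus_{l,j\geq0}H^0(X,lL+j(L-Z))$, which is finitely
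generated by Zariski's theorem \cite{Zar62}. The filtration $w=\ord_Z$
therefore defines an ample test configuration. It is normal because the
graded ring of a valuation is a domain. By Lemma~\ref{lem:blocks}(1), its
total weight is $\sum_jjn_{m,j}+O(m^{n-1})$. Lemma~\ref{lem:sum} with
$\phi(x)=x$ gives $\DF=0$. The limit distribution of $w/m$ has density
proportional to $p$, so the test configuration is nontrivial. It is not a
product because $H^0(X,T_X)=0$.
\end{proof}

\section{Affine concave transforms}\label{sec:affine}

\begin{setup}\label{setup}
In this section and the next, $\tau(P)$ has infinite order. We fix a normal
ample test configuration $(\cX,\cL)$ for $(X,L)$ of exponent $r$, with weight
function $w$. Degrees $m$ are multiples of $r$ and at least $2g+1$. By
Lemma~\ref{lem:blocks}(2), each $V_{m,j}$ with $j<m$ is a subquotient of
$R_m$. We give it the induced weight, which is again superadditive on
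products, and denote its total weight by $W_{m,j}$.

A \emph{flag} will mean an ordering of the curves $C_0,\dots,C_k$ together
with a point $z_i\in C_i$ for each $i$. Starting from $Z\simeq Y$ and fixing
the coordinates at the points $z_i$ in the chosen order, we obtain a flag of
subvarieties of $X$. We write its valuation as $\nu=(j,y_0,\dots,y_k)$, where
$j=\ord_Z$ and $y_i$ belongs to $C_i$ whatever the ordering.

On $V_{m,j}$, the values of $(y_0,\dots,y_k)$ form a product of sets. The
$i$-th set consists of all but $g_i$ of the integers in $[0,mh_i(j/m)]$. So
for every flag the Okounkov body is
\[
\Omega=\{(x,y)\mid0\leq x\leq1,\ y\in\Omega_x\},\qquad
\Omega_x=\prod_{i=0}^k[0,h_i(x)].
\]
Let $G$ be the concave transform for a given flag. For $t\in[0,1]^{k+1}$, put
\begin{gather*}
\widetilde G(x,t)=G\bigl(x,h_0(x)t_0,\dots,h_k(x)t_k\bigr),\qquad
\phi(x)=\int_{[0,1]^{k+1}}\widetilde G(x,t)\,dt,\\
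D_{m,j}=m\,n_{m,j}\,\phi(j/m)-W_{m,j}.
\end{gather*}
For fixed $t$, the argument of $G$ moves along a line segment. Hence
$\widetilde G(\cdot,t)$ and $\phi$ are continuous and concave.
\end{setup}

\subsection{A formula for the invariant}

\begin{lem}\label{lem:box}
Let $C_i$ be the first curve of the flag, and let $\Phi\subset Y$ be the
fiber over $z_i$. Put $x=j/m$ and $U_e=H^0(Y,N_{m,j}-e\Phi)\subset V_{m,j}$.
Assume that $N_{m,j}-e\Phi$ has degree at least $2g_{i'}+1$ on every
$C_{i'}$. Then:
\begin{enumerate}
\item the mean weight of $U_e$ is at most $m$ times the average of
$G(x,\cdot)$ over $\Omega_x\cap\{y_i\geq e/m\}$;
\item the mean weight of $U_e/U_{e+1}$ is at most $m$ times the average of
$G(x,\cdot)$ over $\Omega_x\cap\{y_i=e/m\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Replace $(m,j,e)$ by $(lm,lj,le)$ for $l\geq1$. The resulting spaces form the
section ring of $N_{m,j}-e\Phi$ on $Y$ in case (1), and of its restriction to
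$\Phi$ in case (2). Their weights define a filtration of this ring. The jumps
in degree $l$ are numbers $w_{lm}(\alpha)\leq lm\,G(\alpha/lm)$. As
$l\to\infty$, the points $\alpha/lm$ become equidistributed in the stated
box. Since $G$ is continuous, the assertion follows from
Lemma~\ref{lem:chow}.
\end{proof}

\begin{prop}\label{prop:formula}
For every flag, $D_{m,j}\geq0$ when $j\leq m-2$, and
$D_{m,m-1}=O(m^{n-1})$. The limit $\delta=\lim_mm^{-n}\sum_jD_{m,j}$ exists
and is nonnegative, and
\begin{equation}\label{eq:formula}
a_0\DF(\cX,\cL)=\int_{(0,1)}F\,d(-\phi')+2\delta\geq0.
\end{equation}
\end{prop}

\begin{proof}
The first assertion is Lemma~\ref{lem:box}(1) with $e=0$. The second holds
because $n_{m,m-1}=O(m^{n-2})$. The total weight of $R_m$ is
$\sum_jW_{m,j}$, and Theorem~\ref{thm:BC} gives
$b_0=\int_\Omega G=b_0(\phi)$. By Lemma~\ref{lem:sum}, the limit $\delta$
exists and equals $b_1(\phi)-b_1$. Now combine \eqref{eq:DF} and
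\eqref{eq:profile}.
\end{proof}

For the rest of this section we assume that $\DF(\cX,\cL)=0$. Then, for every
flag, $\phi$ is affine and $\delta=0$.

\subsection{Separation of variables}

\begin{lem}\label{lem:split}
For every flag there are continuous concave functions $u_0,\dots,u_k$ on
$[0,1]$, each with integral zero, such that
\begin{equation}\label{eq:split}
\widetilde G(x,t)=\phi(x)+\sum_{i=0}^kh_i(x)u_i(t_i).
\end{equation}
\end{lem}

\begin{proof}
The continuous function
$2\widetilde G(\frac12,t)-\widetilde G(0,t)-\widetilde G(1,t)$ is
nonnegative. Its integral is zero because $\phi$ is affine. So it vanishes,
and $\widetilde G(\cdot,t)$ is affine for every $t$.

Let $t$ lie in the open cube. An affine majorant of $G$ which touches $G$ at
one interior point of the corresponding segment touches it along the whole
segment. Hence the superdifferential of $G$ is constant along the open
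segment, and so is the right derivative of $G$ in $y_i$. Denote this
derivative by $v_i(t)$. The right derivative of $\widetilde G$ in $t_i$ is
then $h_i(x)v_i(t)$.

It follows that changing $t_i$ alone changes $\widetilde G$ by $h_i(x)$ times
a number independent of $x$. A mixed second difference of $\widetilde G$ in
$t_i$ and $t_{i'}$, with $i\ne i'$, is thus a constant multiple of both $h_i$
and $h_{i'}$. These functions are not proportional, so the difference is
zero. Therefore $\widetilde G=\sum_ih_i(x)u_i(t_i)+c(x)$ for some functions
$u_i$ and $c$. Normalizing the integrals of the $u_i$ gives $c=\phi$. The
identity extends to the boundary by continuity.
\end{proof}

\begin{lem}\label{lem:peel}
If $C_i$ is the first curve of the flag, then $u_i(0)\geq0$.
\end{lem}

\begin{proof}
Write $u=u_i$ and suppose that $u(0)<0$. Since $\int u=0$, the function $u$
has a first zero $\theta\in(0,1)$. Let $m$ be large and $j\leq m/2$. Put
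\[
\ell=mh_i(j/m),\qquad e=\lfloor\theta\ell\rfloor,\qquad
n'=\frac{n_{m,j}}{\ell+1-g_i}.
\]
In the notation of Lemma~\ref{lem:box}, $W_{m,j}$ is the sum of the total
weights of $U_e$ and of $U_l/U_{l+1}$ for $0\leq l<e$. These spaces have
dimensions $(\ell-e+1-g_i)n'$ and $n'$. That lemma and \eqref{eq:split} give
\[
-D_{m,j}\leq n'\ell\left(\frac{\ell-e+1-g_i}{\ell-e}\,
\ell\int_{e/\ell}^1u+\sum_{l=0}^{e-1}u(l/\ell)\right).
\]
We have $g_i\geq1$ and $\int_{e/\ell}^1u=-\int_0^{e/\ell}u\geq0$. The
trapezoidal rule underestimates the integral of a concave function. Hence
\[
-D_{m,j}\leq n'\ell\left(\sum_{l=0}^{e-1}u(l/\ell)-\ell\int_0^{e/\ell}u\right)
\leq\frac{n'\ell}2\bigl(u(0)-u(e/\ell)\bigr).
\]
As $m\to\infty$, $u(e/\ell)$ tends to zero uniformly in $j\leq m/2$. So there
is $c>0$ with $D_{m,j}\geq cm^{n-1}$ for all these $j$. By
Proposition~\ref{prop:formula} this gives $\delta>0$, a contradiction.
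\end{proof}

\subsection{Rational slices}

For a rational number $x\in(0,1)$ and sufficiently divisible $m$, the spaces
$V_{m,xm}$ form the section ring of an ample class on $Y$. Its filtration
does not depend on the flag.

\begin{lem}\label{lem:slice}
The concave transform of $\bigoplus_mV_{m,xm}$ is $G(x,\cdot)$. The function
$\phi$ and the numbers $\max u_i$ and $\min u_i$ do not depend on the flag.
\end{lem}

\begin{proof}
By \eqref{eq:wG}, the transform is at most $G(x,\cdot)$. Let $y$ be a
rational interior point of $\Omega_x$ and let $\lambda<G(x,y)$. Then $(x,y)$
is a rational interior point of $\Omega^\lambda$. So it equals $\nu(s)/m$ for
some $s$ with $w(s)\geq\lambda m$. This proves the reverse inequality at $y$,
and then everywhere by continuity.

By Theorem~\ref{thm:BC}, the distribution of $G(x,\cdot)$ on $\Omega_x$ does
not depend on the flag. Neither does its mean $\phi(x)$. Put
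$\Lambda_i(z)=\log\int_0^1\exp(zu_i(t))\,dt$ for $z\in\mathbb R$, and let
$\Delta_i$ be the difference of the functions $\Lambda_i$ for two flags. By
\eqref{eq:split},
\[
\sum_{i=0}^k\Delta_i\bigl(zh_i(x)\bigr)=0
\]
for all $z$ and all rational $x\in(0,1)$. For $l\geq k$, the powers
$h_0^l,\dots,h_k^l$ are linearly independent, because no two of the $h_i$ are
proportional. So the Taylor coefficients of the analytic function $\Delta_i$
vanish in all degrees $l\geq k$, and $\Delta_i$ is a polynomial. It is
$O(|z|)$ since $u_i$ is bounded, and $\Delta_i(0)=\Delta_i'(0)=0$. Hence
$\Delta_i=0$. Finally, $\max u_i$ and $\min u_i$ are the limits of
$\Lambda_i(z)/z$ as $z\to\pm\infty$.
\end{proof}

\begin{prop}\label{prop:affine}
There are $a,b\in\mathbb R$ such that $G(x,y)=a+bx$ for every flag.
\end{prop}

\begin{proof}
Put $o_i=\max u_i-\min u_i$. We must show that all $o_i$ vanish, so suppose
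otherwise. Choose a rational $x\in(0,1)$ at which the nonzero numbers among
the $h_i(x)o_i$ are distinct, and abbreviate $h_i=h_i(x)$. Let $i$ be the
index for which $h_io_i$ is largest. Choose $\eta>0$ such that
\begin{equation}\label{eq:eta}
\eta<-h_i\min u_i,\qquad \eta<h_io_i-h_{i'}o_{i'}\quad(i'\ne i).
\end{equation}
Put
\[
\lambda=\phi(x)+\sum_{i'\neq i}h_{i'}\max u_{i'}+h_i\min u_i+\eta,\qquad
T_m=\{\sigma\in V_{m,xm}\mid w(\sigma)\geq\lambda m\}.
\]
By Lemma~\ref{lem:slice}, the graded linear series $T_\bullet$ does not
depend on the flag. We have $\lambda<\max G(x,\cdot)$. So for every flag the
Okounkov body of $T_\bullet$ is $\{G(x,\cdot)\geq\lambda\}$. We now use three
different kinds of flags. We write $[C_{i'}]$ for the class of a curve in $Y$
along which only the coordinate $i'$ varies.

\medskip\noindent
\textbf{Step 1.} We find a prime divisor $\Gamma\subset Y$ and $c>0$ such
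that $\Gamma\cdot[C_i]>0$ and $\ord_\Gamma\geq cm$ on $T_m$ for all $m$.

Choose a nonzero $\sigma$ whose weight exceeds $\lambda$ times its degree.
Multiplying a fixed very ample block by a high power of $\sigma$, we see that
some $T_{m_1}$ contains a very ample system plus a fixed divisor. The same
then holds for all multiples $m$ of $m_1$. For these $m$, let $\Fix_m$ be the
fixed divisor of $T_m$. Choose a very general curve $C'\simeq C_i$ of the kind
just described. It avoids the base loci of all the moving parts, which have
codimension at least two. So $T_m|_{C'}$ maps $C'$ birationally onto a curve
of degree $mh_i-\Fix_m\cdot C'$.

Take a flag whose one-dimensional member is $C'$. By \eqref{eq:split},
$G(x,y)<\lambda$ whenever $y_i/h_i$ is near a minimum point of $u_i$. So the
Okounkov body of $T_\bullet$ meets the edge $\{y_{i'}=0,\ i'\neq i\}$ in an
interval of length at most $h_i-c'$, for some $c'>0$. This gives
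\[
\dim T_{lm}|_{C'}\leq lm(h_i-c')+1.
\]
Letting $l\to\infty$ and comparing with the Hilbert polynomial of the image
curve, we get $\Fix_m\cdot C'\geq c'm$. The divisors $\Fix_m/m$ decrease
along the sequence $m=l!\,m_1$. Their limit therefore has a component
$\Gamma$ with $\Gamma\cdot C'>0$ and coefficient $c>0$. Taking powers of
sections gives $\ord_\Gamma\geq cm$ in every degree.

\medskip\noindent
\textbf{Step 2.} We show that $\Gamma$ is a fiber of $Y\to C_i$.

Let $i'\neq i$, and take a flag in which $C_{i'}$ comes first. Let $\Phi$ be
the fiber over $z_{i'}$. It differs from $\Gamma$, since
$\Phi\cdot[C_i]=0$. By \eqref{eq:split} and the second inequality in
\eqref{eq:eta}, $G(x,\cdot)$ exceeds $\lambda$ somewhere on the face
$y_{i'}=h_{i'}$. So for every $\epsilon>0$, some nonzero $\sigma\in T_m$
satisfies
\[
\operatorname{div}(\sigma)\geq(h_{i'}-\epsilon)m\Phi+cm\Gamma.
\]
Intersecting with the movable class $[C_{i'}]$ gives
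$c\,\Gamma\cdot[C_{i'}]\leq\epsilon$. Thus $\Gamma\cdot[C_{i'}]=0$, and
$\Gamma$ contains every curve in the direction $i'$ that it meets. As this
holds for all $i'\neq i$, the divisor $\Gamma$ is the fiber over a point
$z_i\in C_i$.

\medskip\noindent
\textbf{Step 3.} We reach a contradiction.

Take a flag in which $C_i$ comes first, with this point $z_i$. By Step~1, the
Okounkov body of $T_\bullet$ misses the face $y_i=0$. So $G(x,\cdot)<\lambda$
on this face. Maximizing \eqref{eq:split} over the face gives
\[
h_iu_i(0)<h_i\min u_i+\eta<0.
\]
This contradicts Lemma~\ref{lem:peel}.
\end{proof}

\section{Classification of zero-invariant test configurations}
\label{sec:class}

\begin{thm}\label{thm:class}
In Set-up~\ref{setup}, if $\DF(\cX,\cL)=0$, then $(\cX,\cL)$ is trivial.
\end{thm}

\begin{proof}
Fix a flag. Proposition~\ref{prop:affine} and \eqref{eq:wG} give
\begin{equation}\label{eq:bound}
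w(s)\leq am+b\ord_Z(s)\qquad(0\neq s\in R_m)
\end{equation}
for all positive multiples $m$ of $r$. If $b=0$, then the test configuration
is trivial by Theorems~\ref{thm:BC} and~\ref{thm:tc}. It remains to exclude
the two other signs.

\medskip\noindent
\textbf{Step 1.} We exclude $b>0$.

In this case $\max G=a+b$. Since the Rees algebra is finitely generated, some
nonzero $s\in R_m$ with $m>0$ has $w(s)=(a+b)m$. By \eqref{eq:bound}, $s$
vanishes to order at least $m$ along $Z$. This contradicts
Lemma~\ref{lem:blocks}(2).

\medskip\noindent
\textbf{Step 2.} From now on we assume $b<0$. We show that \eqref{eq:bound}
is an equality for most sections.

For $\alpha=(j,y)\in\nu(R_m\setminus\{0\})$, put
$\epsilon_m(\alpha)=am+bj-w_m(\alpha)\geq0$. Since $\delta=0$,
\begin{equation}\label{eq:defect}
\sum_\alpha\epsilon_m(\alpha)=\sum_jD_{m,j}=o(m^n).
\end{equation}
Let $\|\cdot\|$ be the distance to $\mathbb Z$. The weights are integers, so
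$\epsilon_m(\alpha)\geq\|am+bj\|$. For $j\leq m/2$, the dimension $n_{m,j}$ is
at least a fixed positive multiple of $m^{n-1}$. Hence
$\sum_{j\leq m/2}\|am+bj\|=o(m)$. Comparing consecutive values of $j$ gives
$b\in\mathbb Z$. Then $\|am\|\to0$, and comparing consecutive values of $m$
gives $ar\in\mathbb Z$. So the $\epsilon_m(\alpha)$ are integers. By
\eqref{eq:defect}, all but $o(m^n)$ of them vanish.

Define vector spaces
\[
A_{m,j}=\{s\in R_m\mid\ord_Z(s)\geq j,\ w(s)\geq am+bj\}.
\]
They satisfy $A_{m,j}A_{m',j'}\subset A_{m+m',j+j'}$. Since $b<0$,
\eqref{eq:bound} shows that every nonzero element of $A_{m,j}$ has order
exactly $j$ along $Z$. So $A_{m,j}$ injects into $V_{m,j}$. By the previous
paragraph, we can choose $j_m\leq m/2$ such that
\begin{equation}\label{eq:full}
\dim A_{m,j_m}=(1-o(1))\,n_{m,j_m}.
\end{equation}

\medskip\noindent
\textbf{Step 3.} We show that the ratio of two nonzero elements of $A_{m,j}$
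is pulled back from $Y$.

The quotients $s/s'$ with $s,s'\in A_{m,j}$ and $s'\neq0$, taken over all
$(m,j)$, form a subfield $K\subset\mathbb C(X)$. Its nonzero elements have
order zero along $Z$. So restriction to $Z$ embeds $K$ into $\mathbb C(Y)$.

This embedding is surjective. Indeed, write $f\in\mathbb C(Y)$ as a quotient
$t/t'$ of sections of a fixed exterior product $N$ of line bundles. The space
$H^0(Y,N_{m,j_m}-N)$ has dimension $(1-o(1))n_{m,j_m}$. By \eqref{eq:full},
for large $m$ it contains a nonzero $\sigma$ such that $\sigma t$ and
$\sigma t'$ both lie in the image of $A_{m,j_m}$. The quotient of their lifts
restricts to $f$.

Thus $K\simeq\mathbb C(Y)$, and the inclusion $K\subset\mathbb C(X)$ defines
a dominant rational map $X\dashrightarrow Y$. Since $Y$ contains no rational
curve, this map contracts the general fiber of $\pi$. Hence
$K\subset\pi^*\mathbb C(Y)$.

\medskip\noindent
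\textbf{Step 4.} We contradict the nonsplitting of \eqref{eq:ext}.

Write $j=j_m$. We have
\[
A_{m,j}\subset H^0(X,mL-jZ)=H^0(Y,\Sym^{m-j}\cE\otimes N_{m,j}).
\]
By Step~3, $A_{m,j}$ generates a subsheaf of rank one. Its saturation
$\mathcal N$ is a line bundle. The map $\mathcal N\to N_{m,j}$ induced by
$\cE\to\cO_Y$ is nonzero, because $A_{m,j}$ injects into $V_{m,j}$. So
$\mathcal N\cdot[C_i]\leq mh_i(j/m)$ for $i\geq1$. Restricting to a general
curve $E\times\{\mathrm{pt}\}$ and using \eqref{eq:slope}, we also get
\[
\mathcal N\cdot[C_0]\leq(k+1)(m-j)-(m-j)=k(m-j).
\]
On sections of $\mathcal N$, the coordinate $y_i$ of the flag valuation lies
between $0$ and $\mathcal N\cdot[C_i]$. Therefore
\[
\dim A_{m,j}\leq h^0(Y,\mathcal N)
\leq\prod_{i=0}^k\bigl(\mathcal N\cdot[C_i]+1\bigr)
\leq\Bigl(\frac k{k+1}+o(1)\Bigr)n_{m,j}.
\]
This contradicts \eqref{eq:full}.
\end{proof}

\section{Proofs of Theorems A and B}\label{sec:main}

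\begin{proof}[Proof of Theorem~\ref{thm:A}]
Take $X$, $L_0$ and $\tau$ from Construction~\ref{cons:X}.
Proposition~\ref{prop:geometry} gives ampleness and $H^0(X,T_X)=0$. Part (2)
follows from Proposition~\ref{prop:formula} and Theorem~\ref{thm:class}. Part
(3) is contained in Proposition~\ref{prop:Z}.

We next prove K-semistability for arbitrary $P$. Choose $P'\in\Pic^0(X)$ such
that $\tau(P\otimes P')$ has infinite order. Let $(\cX,\cL)$ be a normal ample
test configuration for $(X,L)$, where we divide $\cL$ by the exponent. Let
$\cX'$ be the normalized graph of $\cX\dashrightarrow X\times\mathbb A^1$.
For rational $\epsilon\in(0,1)$, the $\mathbb Q$-line bundle
$(1-\epsilon)\cL+\epsilon L+P'$ is relatively ample on $\cX'$; here we omit
pullbacks. It defines a test configuration for $(X,L\otimes P')$, whose
invariant is nonnegative by (2). The Donaldson--Futaki invariant is given by
intersection numbers on the compactified total space
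\cite[Proposition~3.12]{BHJ17}. So these invariants converge to
$\DF(\cX,\cL)$ as $\epsilon\to0$. This proves (1).

Finally, an extremal metric on $X$ is cscK because there are no holomorphic
vector fields. A cscK metric in $c_1(L_0)$ would make $(X,L_0)$ K-polystable
\cite{BDL20}, contrary to (3). This proves (4).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
This is contained in Proposition~\ref{prop:Z}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:numerical}]
The line bundles in parts (2) and (3) of Theorem~\ref{thm:A} have the same
first Chern class, which proves (1). For (2), polarize the projection
$X\times\Pic^0(E)\to\Pic^0(E)$ by the tensor product of $L_0$ with the
pullback of a Poincar\'e bundle on $E\times\Pic^0(E)$.
\end{proof}

\end{document}
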